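\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}
\title{The Optimal Monotonicity Formula for the Landau-Lifshitz-Gilbert Equation in Dimensions Three and Higher}
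\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the harmonic map heat flow in dimension $n$, Struwe's monotonicity formula bounds the energy in a ball of radius $\rho$ by $C\rho^{n-2}$. We determine what replaces this for the Landau-Lifshitz-Gilbert equation. For each $n\ge3$ and each ratio of damping to precession there is an exponent $\gamma_*>0$ and a monotonicity formula, valid for all targets, that gives the bound $C\rho^{\gamma_*}$. No larger exponent is valid, even for compact K\"ahler targets. We give explicit bounds for $\gamma_*$, which show that $\gamma_*<n-2$ as soon as any precession is present. In particular the scale-invariant energy of a smooth solution can diverge at the first singular time. The proof relies on convex duality and on realizing a prescribed energy-momentum tensor by a flow into a complex torus.
\end{abstract}

\section{Introduction}

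The continuum theory of ferromagnets describes a sample by a unit vector field $u$. At small scales its energy is dominated by the exchange term
\[
E[u]=\int e,\qquad e=\tfrac12|\nabla u|^2 .
\]
The field precesses about the tension $\tau(u)=-\delta E/\delta u$, and damping relaxes it toward $\tau(u)$. For maps into $S^2$ the precession term is $u\wedge\tau(u)$. Ko \cite{ko} studied the analogous flow into a closed surface in $\R^3$, where $u\wedge$ is replaced by the cross product with the normal. Both operations rotate the tangent space through a right angle. We take as target any compact Riemannian manifold $\mN$ with an orthogonal almost complex structure $J$. After rescaling time, the Landau-Lifshitz-Gilbert equation (LLG) reads
\begin{equation}\label{llg}
\partial_tu=\alpha\,\tau(u)+\beta J\tau(u),\qquad \alpha>0,\quad\alpha^2+\beta^2=1 .
\end{equation}
An equivalent form is
\begin{equation}\label{llg2}
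\tau(u)=\alpha\,\partial_tu-\beta J\partial_tu .
\end{equation}
Our domain is $\T^n=\R^n/\mathbb{Z}^n$, and maps on it are regarded as periodic maps on $\R^n$.

When $\beta=0$ this is the harmonic map heat flow. Its regularity theory for $n\ge3$ rests on Struwe's monotonicity formula \cite{struwe}, which holds for every target and gives
\begin{equation}\label{struwebound}
\int_{B_\rho(x)}e(\cdot,t)\le C\rho^{n-2}
\end{equation}
up to the singular time. This scale-invariant bound is what allows one to rescale around a singularity and pass to a limit. We ask whether (\ref{struwebound}) survives when $\beta\ne0$, and if not, what takes its place. Our main result answers both questions.

\begin{theorem}\label{main}
Let $n\ge3$ and $\beta\neq0$. There is a number $\gamma_*=\gamma_*(n,\alpha)$ with
\begin{equation}\label{bounds}
(n-2)\alpha\ \le\ \gamma_*\ \le\ \min\Big\{\frac{2(n-2)\alpha}{1+\alpha},\ (n+2)\alpha\Big\}\ <\ n-2
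\end{equation}
and with the following two properties.
\begin{itemize}
\item[(a)] There is a positive continuous function $W$ on $(0,\infty)$, depending only on $n$ and $\alpha$, which decays exponentially and satisfies $\int_{\R^n}W(|x|^2/4)\,dx<\infty$, such that the following holds. For every target, every smooth solution of (\ref{llg}) on $\T^n\times[0,T)$ and every $(x_0,t_0)$, the quantity
\[
(t_0-t)^{-\gamma_*/2}\int_{\R^n}e(x,t)\,W\Big(\frac{|x-x_0|^2}{4(t_0-t)}\Big)dx
\]
is nonincreasing for $0\le t<\min(T,t_0)$. Consequently, if $T<\infty$,
\begin{equation}\label{morrey}
\int_{B_\rho(x)}e(\cdot,t)\le C\rho^{\gamma_*}\qquad(x\in\R^n,\ 0\le t<T,\ 0<\rho\le1),
\end{equation}
where $C$ depends only on $n,\alpha,T$ and $\sup|\nabla u(\cdot,0)|$.
\item[(b)] For every rational $\gamma\in(\gamma_*,n-2)$ there are a K\"ahler metric on a compact complex torus and a solution of (\ref{llg}) into it, smooth on $(\T^n\times[-1,0])\setminus\{(0,0)\}$, such that near $(0,0)$
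\[
C^{-1}(|x|^2+|t|)^{(\gamma-n)/2}\le|\nabla u|^2\le C(|x|^2+|t|)^{(\gamma-n)/2}.
\]
In particular $\rho^{2-n}\int_{B_\rho}e(\cdot,-\rho^2)$ diverges like $\rho^{\gamma-(n-2)}$ as $\rho\to0$.
\end{itemize}
\end{theorem}

Thus an arbitrarily weak precession can destroy (\ref{struwebound}), while any positive damping preserves a power of $\rho$. The two sides of (\ref{bounds}) differ by at most $4\alpha$ in every dimension. For $n=3$ they read $\alpha\le\gamma_*\le2\alpha/(1+\alpha)$. The lower bound comes from an explicit Gaussian formula, Theorem \ref{gauss}, which reduces to Struwe's at $\alpha=1$.

Two questions remain open. The number $\gamma_*$ is the threshold of an explicit convex problem in one variable, but we have no closed form for it. Also, part (a) applies to $S^2$ and to all the surfaces of \cite{ko}, whereas the targets in (b) are specially built and of large dimension. We do not decide whether (\ref{struwebound}) fails for the round sphere.

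Weak solutions into $S^2$ were constructed by Alouges and Soyeur \cite{as}. For $n=2$ the energy is scale invariant, and partially regular solutions were obtained by Guo and Hong \cite{gh} and by Ko \cite{ko}. For $n\ge3$ the model result is the theorem of Chen and Struwe \cite{cs} for the heat flow. The lack of a monotonicity formula has been the recognized obstacle to carrying it over; see the introduction of \cite{melcher2}. Moser \cite{moser}, Melcher \cite{melcher} and Wang \cite{wang} worked around it for $n\le4$ by elliptic estimates on time slices, and Liu \cite{liu} used a generalized monotonicity inequality to study stationary solutions. Global regularity is known when the gradient of the data is small in a scale-invariant norm \cite{melcher2,llw}, and Ding and Wang \cite{dw} proved that singularities do form for $n=3,4$. To our knowledge, neither a bound of the form (\ref{morrey}) for large data nor a counterexample to (\ref{struwebound}) was known.

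The main difficulty in (b) is that the target is compact, so the extra energy cannot come from large values of $u$. It has to come from oscillation at a scale much finer than $\sqrt{|t|}$, and damping removes most such oscillation at once. We let the map wind faster and faster around flat tori in the target, whose shapes depend on a second, slower component. The proof has three ingredients:
(i) the description of a solution by a nonnegative Hermitian tensor that obeys linear conservation laws;
(ii) an alternative, by which either a positive homogeneous tensor or a monotonicity formula exists at each exponent;
(iii) the realization of such a tensor by a solution.
The idea of prescribing the stress-energy tensor first and designing the nonlinearity afterwards is due to Tao \cite{tao1,tao2}, and our use of a map with independent second derivatives goes back to Nash \cite{nash}. The winding component is an unbounded, asymptotically self-similar solution of a linear parabolic system, in the spirit of Mooney's examples \cite{mooney}.

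Section \ref{setting} sets up (i) and constructs the tensors behind the upper bound in (\ref{bounds}). Section \ref{mono} proves the Gaussian formula and then (ii). Section \ref{llgsec} carries out (iii) and proves the main result.

\section{The Tensor Setting}\label{setting}

\subsection{Notation and Definitions}

Latin indices run over $1,\dots,n$ and Greek indices over $0,\dots,n$, with $\partial_0=\partial_t$ and $u_\mu=\partial_\mu u$. Repeated Latin indices are summed. We use the parabolic weights $d_0=2$, $d_j=1$, and write $s=-t$, $\varrho=|x|$, $\hat x=x/\varrho$.

For a solution of (\ref{llg}) put
\[
h_{\mu\nu}=\langle u_\mu,u_\nu\rangle,\qquad \omega_{\mu\nu}=\langle Ju_\mu,u_\nu\rangle,\qquad H=h-i\omega .
\]
The matrix $H$ is the Gram matrix of $u_0,\dots,u_n$ for the Hermitian metric of $\mN$, so it is nonnegative. Every smooth map satisfies $\langle\tau(u),u_\mu\rangle=\partial_jh_{j\mu}-\frac12\partial_\mu h_{jj}$. By (\ref{llg2}),
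\begin{equation}\label{cons}
\partial_jh_{j\mu}-\tfrac12\partial_\mu h_{jj}=\alpha h_{0\mu}-\beta\omega_{0\mu},\qquad\mu=0,\dots,n .
\end{equation}
These are the balance laws for energy and momentum.

From now on a \emph{tensor} is any smooth Hermitian matrix field $H=h-i\omega$, with $h,\omega$ real, that satisfies (\ref{cons}). It need not come from a map, and we still write $e=\frac12h_{jj}$. Tensors form a vector space. A tensor is \emph{positive} at a point if it is positive definite there. A tensor on $\mH=\{t\le0\}\setminus\{(0,0)\}$ is \emph{homogeneous of exponent $\gamma$} if $H^\lambda=H$ for all $\lambda>0$, where
\[
H^\lambda_{\mu\nu}(x,t)=\lambda^{n-2-\gamma+d_\mu+d_\nu}H_{\mu\nu}(\lambda x,\lambda^2t).
\]
Then $e$ has degree $\gamma-n$. The map $H\mapsto H^\lambda$ takes tensors to tensors.

\subsection{Invariant Tensors}

Assume $\beta\ne0$. A tensor is \emph{invariant} if it is invariant under $O(n)$. Off the axis $\{x=0\}$ it has the form
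\[
h_{ij}=R\,\hat x_i\hat x_j+\frac{\Theta}{n-1}(\delta_{ij}-\hat x_i\hat x_j),\qquad h_{0i}=F\hat x_i,\qquad\omega_{0i}=G\hat x_i,\qquad\omega_{ij}=0 .
\]
Here $e=\frac12(R+\Theta)$, and $\omega=G\,dt\wedge d\varrho$ is closed. With $\dv F=\partial_\varrho F+(n-1)F/\varrho$, the laws (\ref{cons}) become
\begin{equation}\label{radial}
\beta G=\alpha F-f,\qquad\alpha h_{00}=\dv F+\partial_se,\qquad f:=\tfrac12\partial_\varrho(R-\Theta)+\frac{(n-1)R-\Theta}{\varrho}.
\end{equation}
So any smooth invariant choice of $(h_{ij},h_{0i})$ determines exactly one invariant tensor. We call this choice the \emph{profile} of the tensor.

Off the axis, $H$ is the direct sum of $\Theta/(n-1)$ times the identity on the angular directions and the \emph{radial block}
\[
\begin{pmatrix}h_{00}&F-iG\\F+iG&R\end{pmatrix}.
\]
By (\ref{radial}), the radial block is positive if and only if $R>0$ and
\begin{equation}\label{defect}
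\mD:=\dv F+\partial_se-\frac{\alpha}{R}\Big(f^2+\frac{(F-\alpha f)^2}{\beta^2}\Big)>0 .
\end{equation}

The convex problem that determines $\gamma_*$ is the following. Let $\Gamma$ be the set of $\gamma\in(0,n-2)$ for which some invariant homogeneous tensor of exponent $\gamma$ is positive at every point of $\mH$. By homogeneity it is enough to check positivity on the compact set $S=\{\varrho^2+s=1,\ s\ge0\}$.

\subsection{Constructing Positive Tensors}

Put $q=s/\varrho^2$ and $q_*=1/(2(n-2))$.

\begin{lemma}\label{three}
For $0<\gamma<n-2$ there are invariant homogeneous tensors $H_1,H_2,H_3$ of exponent $\gamma$ with these properties.
\begin{itemize}
\item[(i)] $H_1$ vanishes on the axis. Off the axis it has $\Theta>0$, and it is positive except possibly where $q_*/2\le q\le2q_*$. If $\gamma>2(n-2)\alpha/(1+\alpha)$, it is positive everywhere off the axis.
\item[(ii)] $H_2$ is positive on the axis and vanishes near $\{s=0\}$.
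\item[(iii)] If $\gamma>(n+2)\alpha$, then $H_3$ is nonnegative, and its radial block is positive where $\varrho,s>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $\Lambda>0$ set
\[
\kappa(q)=\Big(\frac{q_*-q}{q_*+q}\Big)^3,\qquad V(q)=\frac{1-\kappa(q)}{2q},\qquad U(q)=\exp\Big(\Lambda\int_0^q\kappa\Big),
\]
and take
\[
R=\Theta=\varrho^{\gamma-n}U(q),\qquad F=V(q)R/\varrho .
\]
The functions $V$ and $U$ are smooth at $q=0$. As $q\to\infty$, $U$ and its derivatives decay exponentially. So the profile is smooth on $\mH$ and vanishes to infinite order on the axis. We have $f=(n-2)R/\varrho$ and
\[
\dv F+\partial_se=\frac{R}{\varrho^2}\Big((\gamma-2)V-2qV'+(1-2qV)\frac{U'}{U}\Big).
\]
Hence $\varrho^2\mD/R=\Lambda\kappa^2+Z(q)$, where
\[
Z=(\gamma-2)V-2qV'-\frac{\alpha}{\beta^2}\big(V^2-2\alpha(n-2)V+(n-2)^2\big).
\]
The function $Z$ is bounded, continuous and independent of $\Lambda$, and $\kappa^2$ is bounded below outside any neighborhood of $q_*$. At $q_*$ we have $V=n-2$ and $-2qV'=2V$, so
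\[
Z(q_*)=(n-2)\Big(\gamma-\frac{2(n-2)\alpha}{1+\alpha}\Big).
\]
Both positivity claims follow on taking $\Lambda$ large.

(ii) Let $\chi$ be a compactly supported cutoff equal to $1$ near $0$, and take
\[
h_{ij}=\chi(\varrho^2/s)\,s^{(\gamma-n)/2}\delta_{ij},\qquad h_{0i}=n\,\chi(\varrho^2/s)\,s^{(\gamma-n)/2-1}x_i .
\]
On the axis the mixed entries vanish, and $\alpha h_{00}=\big(n^2-n(n-\gamma)/4\big)s^{(\gamma-n)/2-1}>0$.

(iii) With $c=(1-\alpha)/4$, take
\begin{equation}\label{third}
R=s^{(\gamma-n-2)/2}\varrho^2e^{-c\varrho^2/s},\qquad\Theta=0,\qquad F=\Big(\frac{\alpha n}{\varrho}+\frac{c\varrho}{s}\Big)R .
\end{equation}
This profile is smooth across the axis and vanishes to infinite order at $s=0$. The computation in Appendix A gives $\mD=(\gamma-(n+2)\alpha)R/(4s)$. So the radial block is positive for $\varrho,s>0$, and $H_3\ge0$ on $\mH$ by continuity.
\end{proof}

\begin{prop}\label{gamma}
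The set $\Gamma$ is open. It contains every $\gamma<n-2$ that exceeds either $2(n-2)\alpha/(1+\alpha)$ or $(n+2)\alpha$.
\end{prop}

\begin{proof}
Multiplying a profile by $(\varrho^2+s)^{\delta/2}$ changes its exponent by $\delta$, and the restriction of the tensor to $S$ depends continuously on $\delta$. So $\Gamma$ is open.

If $\gamma>2(n-2)\alpha/(1+\alpha)$, let $H'=H_1$. If $\gamma>(n+2)\alpha$, let $H'=H_3+\delta H_1$. For small $\delta>0$ the radial block of $H_3$ dominates that of $\delta H_1$ on the compact part of $S$ where $q_*/2\le q\le2q_*$. In both cases $H'$ is nonnegative on $S$ and positive off the axis. Since $H_2$ is positive near the axis, $H'+\delta'H_2$ is positive on $S$ for small $\delta'>0$.
\end{proof}

\section{Monotonicity}\label{mono}

In this section the base point $(x_0,t_0)$ is moved to the origin, so that $s=t_0-t>0$.

\subsection{A Gaussian Formula}

We begin with a formula that is explicit and allows $\beta=0$. Its proof follows Struwe's \cite{struwe}, with a wider Gaussian and a smaller multiple of the momentum law.

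\begin{theorem}\label{gauss}
Let $w=s^{-(n-2)\alpha/2}e^{-\alpha|x|^2/4s}$. Every smooth solution of (\ref{llg}) satisfies
\begin{align*}
\frac{d}{dt}\int_{\R^n}we={}&-\alpha\int_{\R^n}w\,\Big|\partial_tu-(1+\alpha+\beta J)\frac{x\cdot\nabla u}{4s}\Big|^2\\
&-\frac{\alpha(1-\alpha)}{8s^2}\int_{\R^n}w\,\big(|x|^2|\nabla u|^2-|x\cdot\nabla u|^2\big)\ \le\ 0 .
\end{align*}
\end{theorem}

\begin{proof}
Let $D=x\cdot\nabla u/(2s)$. Since $\nabla w=-\alpha xw/(2s)$, the law (\ref{cons}) with $\mu=0$ gives
\[
\frac{d}{dt}\int we=\alpha\int w\Big(\frac{(n-2)e}{2s}-\frac{|x|^2e}{4s^2}-|\partial_tu|^2+\langle\partial_tu,D\rangle\Big).
\]
Multiply (\ref{cons}) for $\mu=i$ by $x_iw/(2s)$ and integrate by parts. This gives
\[
\int w\,\langle\partial_tu,(\alpha+\beta J)D\rangle=\int w\Big(\frac{(n-2)e}{2s}-\frac{\alpha|x|^2e}{4s^2}+\alpha|D|^2\Big).
\]
Eliminating the term containing $n-2$, we get
\[
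\frac{d}{dt}\int we=\alpha\int w\Big(-|\partial_tu|^2+\langle\partial_tu,(1+\alpha+\beta J)D\rangle-\alpha|D|^2-\frac{(1-\alpha)|x|^2e}{4s^2}\Big).
\]
Now complete the square, using $|(1+\alpha+\beta J)D|^2=2(1+\alpha)|D|^2$.
\end{proof}

Taking $t_0=t+\rho^2$ and comparing with time $0$, we obtain for $0<t<T$ and $\rho\le1$
\begin{equation}\label{gaussmorrey}
\int_{B_\rho(x)}e(\cdot,t)\le C(n,\alpha,T)\Big(\frac{\rho}{\sqrt t}\Big)^{(n-2)\alpha}E[u(\cdot,0)].
\end{equation}

\subsection{A Formula for Every Exponent Outside $\Gamma$}

\begin{prop}\label{dual}
Let $\beta\ne0$ and $\gamma\in(0,n-2)\setminus\Gamma$. Then part (a) of Theorem \ref{main} holds with $\gamma$ in place of $\gamma_*$, for a weight $W$ depending only on $n,\alpha,\gamma$.
\end{prop}

\begin{proof}
The weight is produced as a measure by duality. We then show that it is a function with the stated properties. Changing the sign of $\beta$ only conjugates $H$, so this sign plays no role.

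\subsubsection*{Step 1: Separation}
Restrict the invariant homogeneous tensors of exponent $\gamma$ to $S$. They form a linear space of continuous Hermitian matrix fields, which misses the open convex cone of positive fields. By the theorems of Hahn-Banach and Riesz there is a nonzero finite measure $\fm$ on $S$, with values in the nonnegative Hermitian matrices, such that $\int_S\operatorname{tr}(H\,d\fm)=0$ for all these tensors. Averaging makes $\fm$ invariant under $O(n)$. Extend it to $\mH$ by
\[
\langle\fm,H\rangle=\int_0^\infty\!\!\int_S\operatorname{tr}(H^\lambda\,d\fm)\,\frac{d\lambda}{\lambda}.
\]
If $H$ is an invariant tensor with compact support in $\mH$, then $\int_0^\infty H^\lambda\,d\lambda/\lambda$ is an invariant homogeneous tensor. Hence $\langle\fm,H\rangle=0$.

The entry $\fm_{00}$ does not charge the axis. To see this, use the homogeneous profile $h_{ij}=0$, $h_{0i}=\chi(\varrho^2/\delta^2s)\,s^{(\gamma-n)/2-1}x_i$, with $\chi$ as in Lemma \ref{three}. As $\delta\to0$ its mixed entries tend to zero uniformly on $S$. Its entry $h_{00}$ stays bounded, is a fixed positive number on the axis, and tends to zero elsewhere. The claim follows by dominated convergence.

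\subsubsection*{Step 2: Regularity}
In the region $\varrho,s>0$ write
\[
\langle\fm,H\rangle=\int\big(\alpha w\,h_{00}+2AF+\beta YG+P_1R+P_2\Theta\big)\,dx\,dt .
\]
Each of $w,A,Y,P_1,P_2$ is a power of $s$ times a measure in the variable $y=\varrho^2/(4s)$. In particular $w=s^{-\gamma/2}W(y)$. Nonnegativity of $\fm$ means that
\begin{equation}\label{psd}
P_2\ge0,\qquad\begin{pmatrix}\alpha w&A+i\beta Y/2\\A-i\beta Y/2&P_1\end{pmatrix}\ge0 .
\end{equation}
Insert (\ref{radial}) and use $\int Yf=\int(e\dv Y-R\,\partial_\varrho Y-\Theta Y/\varrho)$. Since $F,R,\Theta$ are arbitrary, the vanishing of the pairing in this region is equivalent to
\begin{equation}\label{adjoint}
2A=\partial_\varrho w-\alpha Y,\quad P_1=\tfrac12(\dv Y-\partial_tw)-\partial_\varrho Y,\quad P_2=\tfrac12(\dv Y-\partial_tw)-\frac Y\varrho .
\end{equation}

The first identity shows that $W$ is a function of locally bounded variation. By (\ref{psd}), $A$ and $Y$ then vanish on Lebesgue null sets, so $W$ is locally absolutely continuous. Next, $P_1+P_2=(n-2)Y/\varrho-\partial_tw$ is a function. As $P_1,P_2\ge0$, both are functions. Finally $P_2-P_1=\partial_\varrho Y-Y/\varrho$ shows that $Y$ is locally absolutely continuous.

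Where $W>0$, define $p(y)$ and $\sigma(y)$ by $W'=-pW$ and $Y=\sigma\varrho w/(2s)$. Substituting (\ref{adjoint}) into (\ref{psd}) gives, almost everywhere,
\begin{align}
\gamma-(n-2)\sigma-2y\sigma'-2yp(1-\sigma)&\le0,\label{ode1}\\
\gamma-(n-2)\sigma+2y\sigma'+\frac y\alpha\,(p^2+\sigma^2-2\alpha p)&\le0.\label{ode2}
\end{align}
Conversely, these two inequalities imply (\ref{psd}) when $A,P_1,P_2$ are defined by (\ref{adjoint}). (Theorem \ref{gauss} is the case $p=\sigma=\alpha$.) Adding them, we find
\begin{equation}\label{sum}
p^2+2\alpha p\sigma+\sigma^2\le4\alpha p+\frac{2\alpha}{y}\big((n-2)\sigma-\gamma\big).
\end{equation}
The left side is a positive definite quadratic form because $\alpha<1$. So $p$ and $\sigma$ are bounded on $\{y\ge y_0,\ W>0\}$ for each $y_0>0$. It follows that $W$ is either positive on all of $(0,\infty)$ or identically zero.

If $W\equiv0$, then $A=Y=P_1=P_2=0$, and $\fm$ is carried by the axis and by $\{s=0\}$. The tensor $H_1+H_2$ of Lemma \ref{three} is positive on both sets, which contradicts Step 1. Thus $W>0$. Since $\fm$ is finite on $S$, the function $W(|x|^2/4)$ is integrable near $x=0$.

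\subsubsection*{Step 3: Decay}
Suppose first that $|\sigma|>\alpha/2$ for all large $y$. The left side of (\ref{sum}) is at least $\beta^2\sigma^2$, so $p$ is bounded below by a positive constant for large $y$. Then $W$ decays exponentially.

Otherwise there are arbitrarily large $y_1$ with $|\sigma(y_1)|\le\alpha/2$. For $y>y_1$ redefine $\sigma(y)=\sigma(y_1)$ and $p=\alpha$, keeping $W$ continuous. If $y_1$ is large, (\ref{ode1}) and (\ref{ode2}) still hold. Redefine $\fm$ on $\{y>y_1\}$ by (\ref{adjoint}). The new $\fm$ is nonnegative, and it still annihilates invariant tensors with compact support in $\{s>0\}$. Indeed, the profile of such a tensor splits into a part supported in $\{y<y_1\}$, where Step 1 applies, and a part supported off the axis, where (\ref{adjoint}) applies.

In both cases $w$, $A$, $Y$ and $P_1+P_2$ now decay exponentially in $y$.

\subsubsection*{Step 4: The Formula}
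Let $u$ be a smooth solution, and let $H$ be the average of its tensor over $O(n)$. This is a nonnegative invariant tensor. Multiply its profile by a function $\chi(t)\ge0$ with compact support in the time interval under consideration. By (\ref{radial}), the resulting tensor is $\chi H$ with $-\chi'e/\alpha$ added to the entry $00$. It is annihilated by $\fm$; the decay in Step 3 allows us to remove a spatial cutoff. Therefore
\[
\int\chi'(t)\int_{\R^n}we\,dx\,dt=\langle\fm,\chi H\rangle\ge0 .
\]
The function $t\mapsto\int we\,dx$ is continuous, so it is nonincreasing.

To deduce (\ref{morrey}), choose $x_0$ with $|x_0-x|=3\rho$, and let $t_0=t+\rho^2$. On $B_\rho(x)$ at time $t$ we have $1\le y\le4$. Hence
\[
\rho^{-\gamma}\min_{[1,4]}W\int_{B_\rho(x)}e(\cdot,t)\le(T+1)^{(n-\gamma)/2}\,\sup e(\cdot,0)\int_{\R^n}W(|x'|^2/4)\,dx' .\qedhere
\]
\end{proof}

\section{LLG}\label{llgsec}

We now turn a positive tensor into a solution. Fix a rational $\gamma\in\Gamma$ and put $\eps=(n-2-\gamma)/2>0$.

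\subsection{The Blown-up Domain}

Let $\mQ=(\T^n\times[-1,0])\setminus\{(0,0)\}$. Let $r$ be a smooth positive function on $\mQ$ that equals $(\varrho^2+s)^{1/2}$ near the origin. Choose a positive integer $K$ such that $K\eps$ is an integer. Near the origin use the coordinates
\[
\xi=x/r\in\overline{B_1},\qquad b=r^{1/K}.
\]
Adding the face $\{b=0\}$ to $\mQ$ produces a compact manifold with corners $M$, on which $r$ and $r^\eps$ are smooth. Put $\mA^m=r^mC^\infty(M)$ and $X_\mu=r^{d_\mu}\partial_\mu$. Near the origin,
\begin{equation}\label{frame}
X_0\xi=\xi/2,\qquad X_0r=-r/2,\qquad X_j\xi_i=\delta_{ij}-\xi_i\xi_j,\qquad X_jr=r\xi_j .
\end{equation}

\subsubsection*{Observations}
\begin{itemize}
\item[(1)] The fields $X_\mu$ and the functions $X_\mu r/r$ are smooth on $M$. Hence $\partial_\mu$ maps $\mA^m$ to $\mA^{m-d_\mu}$.
\item[(2)] At each point of $M$ at least one of $X_1,\dots,X_n$ is nonzero.
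\item[(3)] The operators $D_\mu=X_\mu-\eps X_\mu r/r$ are linearly independent at each point of $M$. This is clear on $\mQ$. At $b=0$ it holds because $\eps\neq0$ and, by (\ref{frame}), the vectors $(X_\mu\xi,X_\mu r/r)$ form a basis of $\R^{n+1}$.
\end{itemize}

We call a matrix field $H$ on $\mQ$ \emph{uniformly positive} if the matrix $r^{2\eps+d_\mu+d_\nu}H_{\mu\nu}$ extends smoothly to $M$ and is positive definite at every point of $M$.

\begin{lemma}\label{global}
There is a uniformly positive tensor $H=h-i\omega$ on $\mQ$ such that $\omega=da$ with $a_\mu\in\mA^{-2\eps-d_\mu}$.
\end{lemma}

\begin{proof}
Let $h'-i\omega'$ be a positive invariant homogeneous tensor of exponent $\gamma$. The form $\omega'$ is closed, and its Lie derivative along $2t\partial_t+x\cdot\nabla$ is $-2\eps\omega'$. Contracting with this field and dividing by $-2\eps$ gives a homogeneous primitive $a'$. Let $\chi$ be a space-time cutoff with small support, equal to $1$ near the origin. Set
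\[
h_{ij}=\chi h'_{ij}+\Lambda(1-t)\delta_{ij},\qquad a=\chi a',
\]
and define first $h_{0i}$ and then $h_{00}$ by (\ref{cons}). The term with $\Lambda$ contributes the diagonal matrix with entries $n\Lambda/(2\alpha)$ and $\Lambda(1-t)$. Near the origin the remaining part is $h'-i\omega'$, so the sum is uniformly positive there. The rest of $\mQ$ is relatively compact, and on it the sum is positive for large $\Lambda$.
\end{proof}

\subsection{Constructing the Target}

\begin{prop}\label{realize}
Let $H$ be as in Lemma \ref{global}. There are a K\"ahler metric on a compact complex torus $\mN$ and a smooth solution $u:\mQ\to\mN$ of (\ref{llg}) whose tensor is $H$.
\end{prop}

\begin{proof}
The solution will be $u=(v,\varphi)$, with values in $\C^k\times\C^l$ modulo a lattice. Both components are real, $v$ is bounded and $\varphi$ has size $r^{-\eps}$. Along the solution the metric will be flat in the first factor. In the second factor it will be given by a Hermitian matrix $B(v)-i\Omega$, with $B$ symmetric and $\Omega$ constant and antisymmetric.

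\subsubsection*{Step 1: The Slow Component}
Let $v:M\to\R^k\subset\C^k$ be a smooth embedding, and put
\[
\tilde h_{\mu\nu}=h_{\mu\nu}-v_\mu\cdot v_\nu,\qquad N=\Delta v-\alpha\,\partial_tv\in\mA^{-2}.
\]
After multiplying $v$ by a small constant, $\tilde h-i\omega$ is uniformly positive. From (\ref{cons}),
\begin{equation}\label{cons2}
\partial_j\tilde h_{j\mu}-\tfrac12\partial_\mu\tilde h_{jj}+N\cdot v_\mu=\alpha\tilde h_{0\mu}-\beta\omega_{0\mu}.
\end{equation}

\subsubsection*{Step 2: The Winding Component}
Let the components of $\Xi:M\to\R^{l/2}$ be all monomials of degree at most two in the components of $v$. Their $2$-jets span the space of $2$-jets at each point. So no nonzero differential operator of order at most two at a point annihilates $\Xi$.

Set $\varphi'=r^{-\eps}\Xi$. Then $r^{\eps+d_\mu}\partial_\mu\varphi'=D_\mu\Xi$, and these vectors are independent by Observation (3). We can therefore choose $\varphi''\in\mA^{-\eps}$, with values in $\R^{l/2}$, such that $\varphi''\cdot\partial_\mu\varphi'=a_\mu$ for all $\mu$. Let $\varphi=(\varphi',\varphi'')$, and let $\Omega$ be the form $d\varphi''\wedge d\varphi'$ on $\R^l$. Then
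\begin{equation}\label{symp}
\Omega(\varphi_\mu,\varphi_\nu)=\omega_{\mu\nu}.
\end{equation}

The maps $\hat\varphi_\mu=r^{\eps+d_\mu}\varphi_\mu$ are smooth on $M$. At every point of $M$ they have two properties:
\begin{itemize}
\item[(F1)] $\hat\varphi_0,\dots,\hat\varphi_n$ are linearly independent;
\item[(F2)] for each nonzero tangent vector $Z$ to $M$, some $Z\hat\varphi_j$ lies outside their span.
\end{itemize}
For (F2), choose $j$ with $X_j\neq0$. The operator $ZD_j-\sum c_\mu D_\mu$ has a nonzero symbol of order two, so it does not annihilate $\Xi$.

\subsubsection*{Step 3: The Metric Along the Solution}
We look for smooth maps $\hat\psi_1,\dots,\hat\psi_n:M\to\R^l$ such that
\begin{align}
\hat\psi_j\cdot\hat\varphi_\mu&=r^{2\eps+1+d_\mu}\,\tilde h_{j\mu},\label{lin1}\\
\hat\psi_j\cdot d\hat\varphi_j&=\tfrac12\,d\big(r^{2\eps+2}\tilde h_{jj}\big)-r^{2\eps+2}N\cdot dv .\label{lin2}
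\end{align}
The second line is an identity of $1$-forms on $M$, and all right sides are smooth on $M$. This is a pointwise linear system. It is surjective: a relation among its equations consists of numbers $c_{j\mu}$ and a tangent vector $Z$ with $\sum_\mu c_{j\mu}\hat\varphi_\mu+Z\hat\varphi_j=0$ for all $j$, and (F2) and (F1) force $Z=0$ and $c=0$. So a smooth solution exists.

Put $\psi_j=r^{-\eps-1}\hat\psi_j$. On $\mQ$ the system says that
\[
\psi_j\cdot\varphi_\mu=\tilde h_{j\mu},\qquad\psi_j\cdot\partial_\mu\varphi_j=\tfrac12\partial_\mu\tilde h_{jj}-N\cdot v_\mu .
\]
Define $\psi_0\in\mA^{-\eps-2}$ by
\begin{equation}\label{noether}
\partial_j\psi_j=\alpha\psi_0-\beta\,\Omega(\varphi_0,\cdot\,).
\end{equation}
Pairing with $\varphi_\mu$ and using (\ref{symp}) and (\ref{cons2}), we get
\[
\alpha\,\psi_0\cdot\varphi_\mu=\partial_j\tilde h_{j\mu}-\tfrac12\partial_\mu\tilde h_{jj}+N\cdot v_\mu+\beta\omega_{0\mu}=\alpha\tilde h_{0\mu}.
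\]
Thus $\psi_\mu\cdot\varphi_\nu=\tilde h_{\mu\nu}$ is symmetric in $\mu$ and $\nu$. By (F1) there is a smooth field $B$ of symmetric matrices on $M$ with
\[
B\varphi_\mu=\psi_\mu\qquad(\mu=0,\dots,n).
\]
The block of $B$ on the orthogonal complement of the $\hat\varphi_\mu$ is still free, and we take it to be a large multiple of the identity. On the complex span of the $\hat\varphi_\mu$, the Hermitian form $B-i\Omega$ has the matrix $r^{2\eps+d_\mu+d_\nu}(\tilde h-i\omega)_{\mu\nu}$, which is positive. By compactness, $B-i\Omega$ is then positive on $\C^l$ at every point of $M$.

Differentiating $B(\hat\varphi_j,\hat\varphi_j)=r^{2\eps+2}\tilde h_{jj}$ and using (\ref{lin2}) gives
\begin{equation}\label{tangent}
(dB)(\hat\varphi_j,\hat\varphi_j)=2r^{2\eps+2}N\cdot dv\qquad\text{on }M .
\end{equation}

\subsubsection*{Step 4: Extending the Metric}
Identify $M$ with $v(M)$. We extend $B$ to $\C^k$ so that, along $M$ and for every $V\in\C^k$,
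\begin{equation}\label{base}
(\partial_VB)(\hat\varphi_j,\hat\varphi_j)=2r^{2\eps+2}\re\big((N+i\beta\,\partial_tv)\cdot\bar V\big).
\end{equation}
Start with any smooth extension. For $V$ tangent to $M$, (\ref{base}) is (\ref{tangent}), since $v$ is real. The error is therefore a smooth conormal field along $M$. We remove it by adding $\lambda I$ to $B$, where $\lambda$ vanishes on $M$ and $d\lambda$ is this error divided by $\sum_j|\hat\varphi_j|^2$. The inequality $B-i\Omega>0$ persists near $M$, and it also holds for $B=2I$. Patching with a cutoff, we may assume that it holds on $\C^k$ and that $B-2I$ has compact support.

Use coordinates $z\in\C^k$ and $\zeta=\varphi+i\eta\in\C^l$. Let $C(z)$ be a smooth, compactly supported field of symmetric trilinear forms on $\R^l$, to be chosen in Step 5. Consider the potential
\[
\mK=|z|^2+\sum_{a,c}(2\delta_{ac}-i\Omega_{ac})\zeta^a\bar\zeta^c+\chi(\eta)\Big(2\big(B(z)-2I\big)(\eta,\eta)+C(z)(\eta,\eta,\eta)\Big).
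\]
Here $\chi$ is a logarithmic cutoff: $0\le\chi\le1$, $\chi=1$ near $0$, $\chi=0$ for $|\eta|\ge\delta$, and $|\eta||\nabla\chi|+|\eta|^2|\nabla^2\chi|\le\delta$. The complex Hessian of $\mK$ is within $O(\delta)$ of the block diagonal matrix with blocks
\[
I\qquad\text{and}\qquad\chi B+2(1-\chi)I-i\Omega .
\]
For small $\delta$ it is therefore positive, and it defines a K\"ahler metric. The last term of $\mK$ is independent of $\varphi$ and has compact support in $(z,\eta)$. Repeating it periodically, we obtain a K\"ahler metric on
\[
\mN=\C^{k+l}/L(\mathbb{Z}+i\mathbb{Z})^{k+l}
\]
for large $L$. On $\{\eta=0\}$ the complex Hessian has exactly the blocks $I$ and $B(z)-i\Omega$. So the map $u=(v,\varphi)$, which takes values in $\{\eta=0\}$, satisfies
\[
\langle u_\mu,u_\nu\rangle=v_\mu\cdot v_\nu+B(\varphi_\mu,\varphi_\nu)=h_{\mu\nu},\qquad\langle Ju_\mu,u_\nu\rangle=\Omega(\varphi_\mu,\varphi_\nu)=\omega_{\mu\nu}.
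\]

\subsubsection*{Step 5: Verifying the Equation}
Let $\mE=\tau(u)-\alpha\partial_tu+\beta J\partial_tu$. The components of $\tau(u)$ along $\{\eta=0\}$ are given by the first variation of
\[
\frac12\int|\nabla v|^2+B(v)(\varphi_j,\varphi_j),
\]
which does not involve $C$. For a direction $V\in\R^l$ in the variable $\varphi$,
\[
\langle\mE,V\rangle=\partial_j(B\varphi_j)\cdot V-\alpha B(\varphi_0,V)+\beta\,\Omega(\varphi_0,V)=0
\]
by (\ref{noether}). For a direction $V\in\C^k$,
\[
\langle\mE,V\rangle=\re\big((N+i\beta\,\partial_tv)\cdot\bar V\big)-\tfrac12(\partial_VB)(\varphi_j,\varphi_j)=0
\]
by (\ref{base}).

The directions $iV$ with $V\in\R^l$ remain. For them we use the formula for the tension in holomorphic coordinates. With $a,a',c$ summed over all $k+l$ coordinates,
\[
\langle\mE,V'\rangle=\re\Big(\big[\mK_{a\bar c}\big(\Delta u-(\alpha-i\beta)\partial_tu\big)^a+\mK_{aa'\bar c}\,u_j^au_j^{a'}\big]\overline{V'^c}\Big).
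\]
Along $u$ the coefficients are smooth functions of $v$ alone, and they do not depend on $\delta$. The cubic term of $\mK$ contributes only to the third derivatives in $\zeta$, to which it adds $-\frac{3i}{4}C$. Hence
\[
r^{2\eps+2}\langle\mE,iV\rangle=\ell(V)-\tfrac34\,C(v)(\hat\varphi_j,\hat\varphi_j,V),
\]
where $\ell$ is a field of linear forms that is smooth on $M$ and independent of $C$.

The map $C\mapsto C(\hat\varphi_j,\hat\varphi_j,\cdot\,)$ is surjective at every point. Indeed, if a vector $V$ annihilates its range, then the polynomial $Z\mapsto(V\cdot Z)\sum_j(\hat\varphi_j\cdot Z)^2$ vanishes identically, and so $V=0$. We can thus choose $C$ smoothly on $M$ so that $\langle\mE,iV\rangle=0$ for all $V$. Extend $C$ with compact support, and only then fix $\delta$. Now $\mE=0$, which is (\ref{llg2}).
\end{proof}

\subsection{Proof of Main Result}

\begin{proof}[Proof of Theorem \ref{main}]
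For each rational $\gamma\in\Gamma$, Lemma \ref{global} and Proposition \ref{realize} give a solution for which $|\nabla u|^2=h_{jj}$ is comparable to $r^{-2\eps-2}=r^{\gamma-n}$. In particular
\begin{equation}\label{lower}
\int_{B_\rho}e(\cdot,-\rho^2)\ \text{ is comparable to }\ \rho^\gamma\qquad\text{for small }\rho .
\end{equation}
By Proposition \ref{gamma}, $\Gamma$ is open and nonempty, so its rational points are dense in it. Comparing (\ref{lower}) with (\ref{gaussmorrey}) shows that $\Gamma$ has no element below $(n-2)\alpha$. Comparing (\ref{lower}) with Proposition \ref{dual} shows that no element of $\Gamma$ lies below an element of $(0,n-2)\setminus\Gamma$.

Therefore $\Gamma=(\gamma_*,n-2)$ for some $\gamma_*\ge(n-2)\alpha$, and Proposition \ref{gamma} gives the upper bound in (\ref{bounds}). Since $\gamma_*\notin\Gamma$, part (a) is Proposition \ref{dual} at $\gamma=\gamma_*$. Part (b) is given by the solutions above.
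\end{proof}

\begin{remark}
The parabolic rescalings of these solutions about $(0,0)$ have unbounded local energy, so they do not produce a tangent flow of finite local energy. Rescale instead about $(0,t)$ by the length $|t|^{(1+\eps)/2}$, on which the gradient has unit size. Then $v$ becomes constant and the time derivative and second derivatives of $\varphi$ tend to zero. The subsequential limits are static nonconstant affine maps into a flat torus. The model for the singularity is thus neither a harmonic sphere nor a shrinking self-similar solution.
\end{remark}

We close with a consequence of part (a) that applies in particular to $S^2$. A small singular set cannot absorb any energy.

\begin{corollary}
Let $u$ be a smooth solution of (\ref{llg}) on $\T^n\times[0,T)$, with $n\ge3$, $\beta\ne0$ and $T<\infty$. Suppose that $u$ extends smoothly to time $T$ outside a closed set $\Sigma\subset\T^n$ whose $\gamma_*$-dimensional Hausdorff measure is zero. Then $u(\cdot,t)$ converges strongly in $H^1$ as $t\to T$. This holds in particular if $\Sigma$ is finite, or has dimension less than $(n-2)\alpha$.
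\end{corollary}

\begin{proof}
Given $\delta>0$, cover $\Sigma$ by finitely many open balls with $\sum\rho_i^{\gamma_*}<\delta$. By (\ref{morrey}), the energy in their union is at most $C\delta$ for all $t<T$. Outside the union the convergence is smooth.
\end{proof}

\section*{Appendix A}

We compute the quantity (\ref{defect}) for the profile (\ref{third}). Since $\partial_\varrho R/R=2/\varrho-2c\varrho/s$ and $c(1+\alpha)=\beta^2/4$,
\[
f=\Big(\frac n\varrho-\frac{c\varrho}{s}\Big)R,\qquad F-\alpha f=\frac{\beta^2\varrho}{4s}R .
\]
Using $c^2+\beta^2/16=c/2$, we get
\[
\frac{\alpha}{R^2}\Big(f^2+\frac{(F-\alpha f)^2}{\beta^2}\Big)=\frac{\alpha n^2}{\varrho^2}-\frac{2\alpha nc}{s}+\frac{\alpha c\varrho^2}{2s^2}.
\]
On the other hand, $e=R/2$, and
\[
\frac{\dv F}{R}=\frac{\alpha n^2}{\varrho^2}+\frac{(n+2)c-2\alpha nc}{s}-\frac{2c^2\varrho^2}{s^2},\qquad\frac{\partial_se}{R}=\frac{\gamma-n-2}{4s}+\frac{c\varrho^2}{2s^2}.
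\]
Because $c/2-2c^2=\alpha c/2$, the terms in $\varrho^{-2}$ and in $\varrho^2/s^2$ cancel. What remains is
\[
\frac{\mD}{R}=\frac{4(n+2)c+\gamma-n-2}{4s}=\frac{\gamma-(n+2)\alpha}{4s}.
\]

\end{document}
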